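\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Fact}[Prop]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\C{{\mathbb C}} \def\R{{\mathbb R}} \def\N{{\mathbb N}}
\def\cE{{\mathcal E}} \def\cF{{\mathcal F}} \def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\e{\varepsilon}
\def\vol{\operatorname{vol}} \def\Re{\operatorname{Re}}
\def\secref#1{\S\ref{#1}}

\begin{document}

\title{B\'ezout bounds for differentially algebraic entire maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $f:\C^n\to\C^n$ be an entire map. The \emph{transcendental
  B\'ezout problem} asks for a bound on the number of isolated zeros of
  $f$ in a ball in terms of the maximum of $|f|$ on a larger ball.
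  Cornalba and Shiffman showed that for $n\ge2$ no bound exists in
  general. We prove that one does exist, with a universal but
  ineffective function of the maximum, for all maps satisfying
  algebraic differential equations. The equations may have arbitrary
  singularities.

  For two large classes we obtain the sharp bound suggested by
  B\'ezout's theorem. If the components are built from polynomials by
  any number of exponentiations and ring operations, the number of
  zeros is at most a constant times the product of the logarithms of
  their maxima. If they are built from theta functions and solutions of
  linear ODEs, a similar product bound holds. In particular, $n$
  polynomial equations in $E$-functions of linear forms have $O(r^n)$
  isolated solutions in the ball of radius $r$. No genericity or
  transversality is assumed.
\end{abstract}
\maketitle

\section{Introduction}

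\subsection{Three classes of entire functions}

Denote by $B_r\subset\C^n$ the open ball of radius $r$ around the
origin. For an entire function or map $f$ we write
$M(r,f):=\sup_{B_r}|f|$. For $f:\C^n\to\C^n$ we write $N(r,f)$ for the
number of isolated zeros of $f$ in $B_r$, counted with multiplicities.
The zero set may also have components of positive dimension.

An entire function is \emph{differentially algebraic} if its partial
derivatives of all orders generate a field of finite transcendence
degree over $\C$. A map is differentially algebraic if its components
are. We single out two subclasses. The \emph{elementary entire
functions} form the smallest ring of functions on $\C^n$ that contains
the polynomials and is closed under $h\mapsto e^h$. The second subclass
is the following.

\begin{Def}\label{def:special}
  Let $\rho\ge1$. An entire function $g:\C^k\to\C$ is a \emph{special
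  function of rank $\rho$} in each of the following cases.
  \begin{enumerate}
  \item[(a)] We have $k=1$, and $g$ satisfies an equation
    \begin{equation}\label{eq:ode}
      g^{(m)}+b_1g^{(m-1)}+\dots+b_mg=0,\qquad b_j\in\C(t),
    \end{equation}
    with $b_j(t)=O(|t|^{j(\rho-1)})$ as $t\to\infty$.
  \item[(b)] The function $g$ is a component of an entire solution of a
    system $\partial_j\Phi=A_j\Phi$, $j=1,\ldots,k$, where the $A_j$
    are polynomial matrices of degree at most $\rho-1$.
  \item[(c)] We have $\rho=2$, and $g$ is a theta function for a
    lattice of rank $2k$ in $\C^k$.
  \end{enumerate}
\end{Def}

Every entire solution of a linear ODE with polynomial coefficients
falls under (a) for some $\rho$. The exponential and the entire Bessel
and hypergeometric functions have rank $1$, as do all $E$-functions by
Andr\'e's theorem on the slopes of $E$-operators \cite{andre}. The Airy
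function has rank $3/2$ and the error function has rank $2$.

\subsection{Main statements}

Our first result states that the growth of a differentially algebraic
map controls the number of its zeros.

\begin{Thm}\label{thm:da}
  There is a nondecreasing function $\Psi:[0,\infty)\to\N$ with the
  following property. Let $f:\C^n\to\C^n$ be a differentially algebraic
  entire map and $\alpha>1$. Then for all sufficiently large $r$,
  \begin{equation}\label{eq:da}
    N(r,f)\le\Psi\big(M(\alpha r,f)\big).
  \end{equation}
\end{Thm}

One function $\Psi$ serves for all dimensions and all differential
equations. It is obtained by compactness and we have no estimate for
it. For elementary maps we prove the exact analog of B\'ezout's
inequality, with $\log M$ in place of the degree.

\begin{Thm}\label{thm:elementary}
  Let $f_1,\ldots,f_n$ be elementary entire functions on $\C^n$ and
  $\alpha>1$. There is a constant $C$ such that for $r\ge1$,
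  \begin{equation}\label{eq:bezout}
    N(r,f)\le C\prod_{i=1}^n\log\big(2+M(\alpha r,f_i)\big).
  \end{equation}
\end{Thm}

For special functions the bound is moreover uniform in the coefficients
of the system.

\begin{Thm}\label{thm:special}
  For $i=1,\ldots,n$ let $\rho_i\ge0$, and let $G_i$ be a finite set of
  functions $g\circ p$, where $g$ is a special function of some rank
  $\rho$ and $p$ is a polynomial map on $\C^n$ with
  $\rho\deg p\le\rho_i$. Let $f_i$ be an entire function which is a
  quotient of two polynomials of degree at most $d$ in the coordinates
  and the members of $G_i$. Then for $r\ge1$,
  \begin{equation}
    N(r,f)\le C\,r^{\rho_1+\dots+\rho_n},
  \end{equation}
  where $C$ depends only on $G_1,\ldots,G_n$ and $d$.
\end{Thm}

The systems $f_i=\exp(z_i^{k_i})-1$ show that the order of magnitude in
Theorems~\ref{thm:elementary} and~\ref{thm:special} cannot be improved.

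\subsection{Motivation}

\subsubsection{The transcendental B\'ezout problem}

For $n=1$ the estimate~\eqref{eq:bezout} holds for all entire functions
by Jensen's formula. Its extension to $n\ge2$ was a basic question in
Griffiths's function theory of finite order (see \cite{griffiths}).
Cornalba and Shiffman \cite{cs} constructed maps $f:\C^2\to\C^2$ with
$\log M(r,f)=O(\log^2r)$ for which $N(r,f)$ grows faster than any
prescribed function. Thus for general entire maps~\eqref{eq:da} fails
for every choice of $\Psi$.

The known positive results modify the question. Stoll \cite{stoll} and
Carlson \cite{carlson} estimate the number of zeros on average, or
after a generic perturbation. Ji \cite{ji} and Li and Taylor
\cite{li-taylor} assume a lower bound for the Jacobian. Buhovsky,
I.~Polterovich, L.~Polterovich, Shelukhin and Stojisavljevi\'c
\cite{bppss} count together all zeros in one component of
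$\{|f|\le\delta\}$, and bound this coarse count by
$O(\log^{2n-1}(M(\alpha r,f)/\delta))$. These results do not limit the
number of zeros in a region where $f$ is extremely small, and this is
where the zeros of the Cornalba--Shiffman maps lie. Such regions occur
in very simple systems. For instance, if $\lambda$ is a suitable
Liouville number then the map
\begin{equation}
  (z_1,z_2)\mapsto(\sin\pi z_1,\ \sin(\pi\lambda z_1)\sin\pi z_2)
\end{equation}
decays as fast as we please along a sequence of discs in the lines
$z_1=q$, $q\in\N$. Our theorems count all isolated zeros of a given
map, including these.

\subsubsection{Zero counting through differential equations}

Khovanskii's theory \cite{khovanskii} bounds the number of zeros of an
elementary system explicitly on any region where the imaginary parts of
the exponents vary boundedly. For exponential sums with real
frequencies this gives $N(r,f)=O(r^n)$. For complex frequencies a
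covering by unit balls gives $O(r^{2n})$, while Kazarnovskii's
asymptotic formula of order $r^n$ applies to generic systems (see
\cite{kazarnovskii}).

Binyamini \cite{binyamini} proved effective bounds for systems of
\emph{Noetherian} functions on compact domains. These are solutions of
polynomial differential systems without singularities, and his theorem
also allows logarithmic singularities. It gives an effective form
of~\eqref{eq:da} for maps defined by a nonsingular system. However, the
equations of an entire function usually do have singularities, which
need not be logarithmic. For example $g=\int_0^1e^{z_1t+z_2t^2}dt$
satisfies
\begin{equation}\label{eq:example}
  2z_2\,\partial_1g+z_1g=e^{z_1+z_2}-1,
\end{equation}
and the homogeneous equation has the solution $e^{-z_1^2/4z_2}$. The
point of Theorem~\ref{thm:da} is that zeros near the singular locus are
controlled as well.

\subsubsection{What remains open}

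We do not know whether~\eqref{eq:bezout} holds for all differentially
algebraic maps. We also note that the rank in
Theorem~\ref{thm:special} is read from the differential equation, and
may exceed the order of growth of an exceptional solution. The function
$g(t,1)$ in~\eqref{eq:example} is of this kind.

\subsection{Sketch of the proof}

The number of isolated zeros is uniformly bounded in any subanalytic
family of maps, however degenerate its members are. We call a set of
functions \emph{tame} if it fits into such a family.

\subsubsection{Singular equations}

Near the singular locus a solution need not depend analytically on its
initial data. We choose a polydisc, fibered by discs whose boundary
circles avoid the singular locus. Along the circles the dependence is
analytic, and Cauchy's formula recovers the solution inside. Applying
the same integral to \emph{all} nearby initial data, whether or not the
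resulting solutions extend inside, gives an analytic family containing
the solutions that do. This proves Theorem~\ref{thm:da}.

\subsubsection{The sharp exponent}

Suppose that the restrictions of $f$ to balls of radius $\e=r/T$ in
$B_r$, after rescaling, form a tame set. Summing over these balls gives
only $O(T^{2n})$ zeros. We instead impose the equations one at a time.
On the manifold cut out by $f_1,\ldots,f_{j-1}$, tameness implies that
$\log|f_j|$ has gradient $O(1/\e)$ on average. This statement is
unaffected by the size of $f_j$. The Poincar\'e--Lelong formula, with a
cutoff at the large scale $r$, then shows that each equation costs a
factor $T$ rather than $T^2$.

It remains to determine $T$. For special functions it is read from the
differential equation. For an elementary function $f$ we use an
argument going back to Borel \cite{borel} to show that the exponents in
a shortest expression for $f$ have size $O(\log M)$.

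\subsection{Contents of this paper}

In~\secref{sec:tame} we collect the properties of tame sets and prove
the local gradient estimate. In~\secref{sec:singular} we study singular
systems and prove Theorem~\ref{thm:da}. In~\secref{sec:bezout} we prove
a general B\'ezout inequality for functions that are tame at a given
scale. In~\secref{sec:examples} we deduce Theorems~\ref{thm:special}
and~\ref{thm:elementary} from it.

\section{Tame sets of functions}
\label{sec:tame}

We identify $\C^k$ with $\R^{2k}$, and use the word \emph{definable}
for globally subanalytic sets. These form an o-minimal structure
\cite{gabrielov,vdd}. We recall a standard consequence of o-minimality
and the Cauchy--Crofton formula (see \cite{yc}).

\begin{Fact}\label{fact:uniform}
  Let $Z\subset\R^N\times B_1$ be definable. There is a constant $C$
  such that every fiber $Z_p\subset B_1$ has at most $C$ connected
  components, and every fiber of dimension at most $e$ has
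  $e$-dimensional volume at most $C$.
\end{Fact}

\subsection{Definition and closure properties}

\begin{Def}
  Let $U\subset\C^k$ be an open ball. A set $\cF$ of holomorphic
  functions on $U$ is \emph{tame} if there is a definable set
  $Z\subset\R^N\times U\times\C$ such that the graph of every member of
  $\cF$ is a fiber $Z_p$. A set of maps is tame if the set of their
  components is.
\end{Def}

\begin{Lem}\label{lem:closure}
  The following sets are tame.
  \begin{enumerate}
  \item The set $\{G(p,\cdot):p\in K\}$, where $K\subset\C^N$ is
    compact and $G$ is holomorphic near $K\times\bar U$.
  \item The polynomials of degree at most $d$.
  \item A finite union of tame sets.
  \item The set of sums, products, holomorphic quotients and (when
    defined) compositions of members of two tame sets.
  \item A set whose restrictions to each of finitely many balls
    covering $U$ are tame.
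  \end{enumerate}
\end{Lem}
\begin{proof}
  For (1), cover $K$ by finitely many small closed balls. The graph of
  $G$ over the product of such a ball with $\bar U$ is compact and
  subanalytic, hence definable. The remaining constructions are given
  by first-order formulas. For a quotient $h_1/h_2$ one takes the
  closure of the graph over $\{h_2\ne0\}$.
\end{proof}

In particular, adding arbitrary constants to the members of a tame set,
or multiplying them by arbitrary constants, preserves tameness.

We will repeatedly use the following observation to avoid
multiplicities. Let $f$ be a holomorphic map to $\C^n$ defined near
$\bar B_r$. If $c$ is a sufficiently small regular value of $f$, each
isolated zero of multiplicity $\mu$ splits into $\mu$ simple zeros of
$f-c$. Hence
\begin{equation}\label{eq:perturb}
  N(r,f)\le\#\big(f^{-1}(c)\cap B_r\big)<\infty.
\end{equation}

\subsection{The local gradient estimate}

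\begin{Lem}\label{lem:gradient}
  Let $\cF$ be a tame set of functions on $B_1\subset\C^n$. There is a
  constant $C$ with the following property. Let $1\le j\le n$ and
  $f_1,\ldots,f_j\in\cF$, and suppose that $0$ is a regular value of
  $(f_1,\ldots,f_{j-1})$. Put $Y=\{f_1=\dots=f_{j-1}=0\}$. Then
  \begin{equation}
    \int_{Y\setminus\{f_j=0\}}\big|\nabla_Y\log|f_j|\big|\,d\vol\le C.
  \end{equation}
\end{Lem}
\begin{proof}
  Let $m=n-j+1$ be the complex dimension of $Y$. By the Cauchy--Riemann
  equations on $Y$, the gradients of $\log|f_j|$ and $\arg f_j$ have
  the same length. By the coarea formula the integral therefore equals
  \begin{equation}
    \int_{|\zeta|=1}\vol_{2m-1}(Y_\zeta)\,|d\zeta|,\qquad
    Y_\zeta:=Y\cap\{f_j\in\zeta\,\R_{>0}\}.
  \end{equation}
  The sets $Y_\zeta$, for all choices of $f_1,\ldots,f_j$ and $\zeta$,
  are fibers of one definable set. By Sard's theorem
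  $\dim_\R Y_\zeta\le2m-1$ for almost all $\zeta$, and the claim
  follows from Fact~\ref{fact:uniform}.
\end{proof}

\section{Holomorphic solutions of singular systems}
\label{sec:singular}

In this section we consider holomorphic maps
$\phi=(\phi_1,\ldots,\phi_\ell)$ in $n$ variables satisfying
\begin{equation}\label{eq:system}
  S(\phi)\,\partial_j\phi_i=P_{ij}(\phi),\qquad
  i=1,\ldots,\ell,\quad j=1,\ldots,n,
\end{equation}
where $S,P_{ij}$ are polynomials and $S(\phi)\not\equiv0$. Nothing is
assumed about the hypersurface $\{S(\phi)=0\}$.

\subsection{Tameness of bounded solutions}

For $\beta>1$ and $M\ge1$ let $\cN=\cN(n,\ell,d,M,\beta)$ be the set of
triples $\tau=(\phi,S,P)$ satisfying~\eqref{eq:system} such that
\begin{enumerate}
\item $\phi$ is holomorphic on $B_\beta$ and $|\phi|\le M$ there,
\item $S$ and the $P_{ij}$ have degree at most $d$ and coefficients of
  modulus at most $M$,
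\item $\max_{\bar B_1}|S(\phi)|\ge1/M$.
\end{enumerate}
We give $\cN$ the topology of locally uniform convergence of $\phi$ and
convergence of the coefficients. All the conditions are closed, so
$\cN$ is compact by Montel's theorem.

\begin{Prop}\label{prop:singular}
  The maps $\phi|_{B_1}$ with $(\phi,S,P)\in\cN$ form a tame set.
\end{Prop}
\begin{proof}
  Fix $\tau^0=(\phi^0,S^0,P^0)\in\cN$ and $a\in\bar B_1$. We will find
  a ball around $a$ on which the maps $\phi$, for $\tau$ in a
  neighborhood of $\tau^0$, form a tame set. The proposition then
  follows from the compactness of $\bar B_1$ and $\cN$, using items (5)
  and (3) of Lemma~\ref{lem:closure}.

  Since $S^0(\phi^0)\not\equiv0$, there are affine coordinates
  $(x,y)\in\C^{n-1}\times\C$ centered at $a$ such that $S^0(\phi^0)$ is
  not identically zero near $a$ on the $y$-axis. Choose $\eta>0$, and
  then $\eta'>0$, such that $\{|x|\le\eta',\,|y|\le\eta\}$ is contained
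  in $B_\beta$ and $S^0(\phi^0)$ has no zeros on
  \begin{equation}
    \Sigma:=\{|x|\le\eta',\ |y|=\eta\}.
  \end{equation}
  For $|x|\le\eta'$ let $\gamma_x$ be the path in $\Sigma$ that goes
  along the segment from $(0,\eta)$ to $(x,\eta)$, and then along the
  circle $(x,\eta e^{i\theta})$, $0\le\theta\le2\pi$.

  Let $p=(v,S,P)$ consist of an arbitrary vector $v\in\C^\ell$ and
  arbitrary polynomials of degree at most $d$. We impose no
  integrability condition. Consider the ordinary differential equation
  \begin{equation}\label{eq:path}
    \dot\Phi_i=\sum_{j=1}^n(\dot\gamma_x)_j\,
    \frac{P_{ij}(\Phi)}{S(\Phi)},\qquad\Phi(0)=v,
  \end{equation}
  where $(\dot\gamma_x)_j$ are the components of the velocity in the
  original coordinates. For $p^0:=(\phi^0(0,\eta),S^0,P^0)$ it has the
  solution $\phi^0\circ\gamma_x$, along which the denominator does not
  vanish. Hence there is a neighborhood $W$ of $p^0$ such that for
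  $p\in W$ and $|x|<\eta'$ the solution exists along the whole path,
  and depends holomorphically on $(p,x)$. Denote its value at the point
  $\theta$ of the circle by $\Phi(p,x,\theta)$, and set
  \begin{equation}
    G(p,x,y):=\frac1{2\pi}\int_0^{2\pi}\Phi(p,x,\theta)\,
    \frac{\eta e^{i\theta}}{\eta e^{i\theta}-y}\,d\theta.
  \end{equation}
  This map is holomorphic for $p\in W$, $|x|<\eta'$ and $|y|<\eta$.

  Fix a compact neighborhood $K\subset W$ of $p^0$. If
  $\tau=(\phi,S,P)\in\cN$ is close to $\tau^0$ then $S(\phi)$ has no
  zeros on $\Sigma$, and $p:=(\phi(0,\eta),S,P)$ lies in $K$. By
  uniqueness of solutions of~\eqref{eq:path} we have
  $\Phi(p,x,\theta)=\phi(x,\eta e^{i\theta})$. Since $\phi$ is
  holomorphic, Cauchy's formula gives $\phi=G(p,\cdot,\cdot)$. By
  Lemma~\ref{lem:closure}(1) these maps form a tame set on a small ball
  around $a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:da}}

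We first define $\Psi$. Let $k\in\N$, and consider the maps
$(\phi_1,\ldots,\phi_n)$ arising from the finitely many sets
\begin{equation}\label{eq:formats}
  \cN(n,\ell,d,k^2,1+1/k),\qquad n\le\ell\le k,\quad d\le k.
\end{equation}
By Proposition~\ref{prop:singular}, Fact~\ref{fact:uniform}
and~\eqref{eq:perturb}, the number of their isolated zeros in $B_1$,
with multiplicities, is bounded by some number $\Psi(k)$. We take
$\Psi$ nondecreasing, put $\Psi(0)=\Psi(1)$, and extend it by
$\Psi(x):=\Psi(\lceil x\rceil)$.

Let $f$ be differentially algebraic. We may suppose that $f$ is not
constant. Among the partial derivatives of its components, choose a
transcendence basis $t$ of the field that they generate. Let $\phi$ be
the tuple consisting of $f_1,\ldots,f_n$, the members of $t$ and their
first derivatives. Each $\phi_i$ satisfies an equation
$Q_i(t,\phi_i)=0$ in which the derivative of $Q_i$ in the last variable
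is nonzero at $(t,\phi_i)$. Differentiating, we find that
$\partial_j\phi_i\in\C(\phi)$. Taking a common denominator gives a
system~\eqref{eq:system}, of some degree $d$, with
$S(\phi)\not\equiv0$.

Let $\beta=\sqrt\alpha$ and $r\ge1$. The map $\phi^r(w):=\phi(rw)$
satisfies~\eqref{eq:system} with $P$ replaced by $rP$. By the Cauchy
estimates $|\phi^r|=O(M(\alpha r,f))$ on $B_\beta$. Since $f$ is not
constant we also have $r=O(M(\alpha r,f))$. Finally
\begin{equation}
  \max_{\bar B_1}|S(\phi^r)|\ge\max_{\bar B_1}|S(\phi)|>0.
\end{equation}
Thus $(\phi^r,S,rP)\in\cN(n,\ell,d,CM(\alpha r,f),\beta)$, where $C$ is
independent of $r$. For large $r$ the integer
$k=\lceil M(\alpha r,f)\rceil$ exceeds $\ell,d,C$ and $1/(\beta-1)$.
Our triple then restricts to a member of one of the
sets~\eqref{eq:formats}, so $N(r,f)\le\Psi(k)$. \qed

\section{A B\'ezout inequality for tame entire functions}
\label{sec:bezout}

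\subsection{Main statement}

The following notion will play the role of the degree.

\begin{Def}
  Let $T:[1,\infty)\to[1,\infty)$. A set $\cE$ of entire functions on
  $\C^n$ is \emph{$T$-tame} if the functions
  \begin{equation}
    w\mapsto f(a+\e w),\qquad
    f\in\cE,\quad r\ge1,\quad|a|\le r,\quad0<\e\le r/T(r),
  \end{equation}
  form a tame set on $B_1$. We use the same term for a single function
  or map.
\end{Def}

A $T$-tame set is $T'$-tame for every $T'\ge T$. By
Lemma~\ref{lem:closure}, the polynomials of degree at most $d$ are
$1$-tame, and the sums, products and entire quotients of members of two
$T$-tame sets form a $T$-tame set.

\begin{Thm}\label{thm:tame}
  Let $\cE_i$ be $T_i$-tame for $i=1,\ldots,n$, and let $\alpha>1$.
  There is a constant $C$ such that for all
  $f\in\cE_1\times\dots\times\cE_n$ and $r\ge1$,
  \begin{equation}
    N(r,f)\le C\,T_1(\alpha r)\cdots T_n(\alpha r).
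  \end{equation}
\end{Thm}

\subsection{Proof of Theorem~\ref{thm:tame}}

The implied constants below depend only on $n,\alpha$ and the sets
$\cE_i$. Fix $f$ and $r$, and put $R=\alpha r$. We reorder the
components so that $T_1(R)\le\dots\le T_n(R)$. This is harmless, since
there are finitely many orderings.

By Sard's theorem, for almost every $c\in\C^n$ the point
$(c_1,\ldots,c_j)$ is a regular value of $(f_1,\ldots,f_j)$ for every
$j$. Fix such a $c$, small enough for~\eqref{eq:perturb} to hold. Then
\begin{equation}
  Y_j:=\{f_1=c_1,\ldots,f_j=c_j\},\qquad j=0,\ldots,n,
\end{equation}
is empty or a closed complex submanifold of $\C^n$ of dimension $n-j$.
Set
\begin{equation}
  \delta:=\frac{R-r}{2n},\qquad r_j:=R-2j\delta,\qquad
  v_j:=\vol_{2(n-j)}(Y_j\cap B_{r_j}).
\end{equation}
We have $v_0=O(R^{2n})=O(\delta^{2n})$ and $N(r,f)\le v_n$. The theorem
therefore follows by multiplying the estimates of the next lemma.

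\begin{Lem}
  For $j=1,\ldots,n$ we have $v_j=O(\delta^{-2}\,T_j(R)\,v_{j-1})$.
\end{Lem}
\begin{proof}
  Write $Y=Y_{j-1}$, $m=n-j+1$ and $u=\log|f_j-c_j|$. Since $f_j-c_j$
  vanishes to first order along the smooth hypersurface $Y_j\subset Y$,
  both $u$ and its gradient are locally integrable on $Y$.

  Let $\chi\ge0$ be a smooth function, equal to $1$ on $B_{r_j}$ and
  compactly supported in $B_{r_j+\delta}$, with
  $|\nabla\chi|\le2/\delta$. Let $\omega$ be the standard K\"ahler form
  on $\C^n$. Wirtinger's formula, the Poincar\'e--Lelong formula (see
  \cite{chirka}) and integration by parts give
  \begin{equation}
    (m-1)!\,v_j\le\int_{Y_j}\chi\,\omega^{m-1}
    =\frac1\pi\left|\int_Y\partial u\wedge\bar\partial\chi
    \wedge\omega^{m-1}\right|.
  \end{equation}
  Consequently
  \begin{equation}\label{eq:pl}
    v_j=O\Big(\frac1\delta\int_{Y\cap B_{r_j+\delta}}
    |\nabla_Yu|\,d\vol\Big).
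  \end{equation}

  Put $\e=\delta/T_j(R)$, and let $A$ be a maximal $\e$-separated
  subset of $Y\cap B_{r_j+\delta}$. The balls $B(a,\e)$, $a\in A$,
  cover this set. The balls $B(a,\e/2)$ are disjoint and contained in
  $B_{r_{j-1}}$. By Lelong's inequality \cite{chirka}, the volume of
  $Y\cap B(a,\e/2)$ is at least that of a ball of radius $\e/2$ in
  $\C^m$. Hence
  \begin{equation}\label{eq:net}
    \#A=O(\e^{-2m}v_{j-1}).
  \end{equation}

  By our choice of ordering, $\e\le R/T_i(R)$ for all $i\le j$. The
  functions $w\mapsto f_i(a+\e w)-c_i$, for $i\le j$ and $a\in A$,
  therefore belong to a tame set which is independent of $f,r$ and $c$.
  Applying Lemma~\ref{lem:gradient} and rescaling, we obtain
  \begin{equation}\label{eq:local}
    \int_{Y\cap B(a,\e)}|\nabla_Yu|\,d\vol=O(\e^{2m-1}).
  \end{equation}
  Combining~\eqref{eq:pl},~\eqref{eq:net} and~\eqref{eq:local} gives
  $v_j=O(v_{j-1}/(\delta\e))$, as claimed.
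\end{proof}

\section{Special and elementary functions}
\label{sec:examples}

In this section we find the scale at which special and elementary
functions are tame, and prove the two remaining theorems.

\subsection{Special functions}

\begin{Lem}\label{lem:special}
  Let $g:\C^k\to\C$ be a special function of rank $\rho$. Then the
  functions
  \begin{equation}
    s\mapsto g(b+s/\Lambda),\qquad
    b\in\C^k,\quad\Lambda\ge(1+|b|)^{\rho-1},
  \end{equation}
  form a tame set on the unit ball.
\end{Lem}
\begin{proof}
  Note that $\Lambda\ge1$. We follow the cases of
  Definition~\ref{def:special}.

  (a) For $b$ in a fixed compact set the claim follows from
  Lemma~\ref{lem:closure}(1), with parameters $(b,1/\Lambda)$. We may
  therefore suppose that $|b|$ is large. Let $Q$ be a common
  denominator of the $b_j$ in~\eqref{eq:ode}. The function
  $g(b+s/\Lambda)$ satisfies a monic equation of order $m$ with the
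  coefficients
  \begin{equation}
    \Lambda^{-j}b_j(b+s/\Lambda)=\frac{p_j(s)}{q(s)},\qquad
    q(s):=\frac{Q(b+s/\Lambda)}{Q(b)}.
  \end{equation}
  Here $p_j$ and $q$ are polynomials of bounded degree. On the disc
  $|s|\le2$ we have $|q-1|\le1/2$, and the $p_j$ are uniformly bounded
  because $b_j=O(|t|^{j(\rho-1)})$. Thus the equation ranges over a
  compact family with no singularities in this disc. The fundamental
  system of solutions normalized at $s=0$ is holomorphic in $s$ and in
  the coefficients of $p_j,q$. These solutions, and hence their linear
  combinations, form a tame set.

  (b) The vector $\Phi(b+s/\Lambda)$ satisfies a system with the
  polynomial matrices $\tilde A_j(s)=\Lambda^{-1}A_j(b+s/\Lambda)$,
  whose coefficients are uniformly bounded. It equals $X(1)\Phi(b)$,
  where $X'(t)=\sum_js_j\tilde A_j(ts)X(t)$ and $X(0)$ is the identity.
  The matrix $X(1)$ is an entire function of $s$ and the coefficients
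  of the $\tilde A_j$, so Lemma~\ref{lem:closure} applies.

  (c) For $\lambda$ in the lattice we have
  $g(u+\lambda)=e^{L_\lambda(u)+c_\lambda}g(u)$, where $L_\lambda$ is a
  linear form of norm $O(|\lambda|)$. Write $b=b'+\lambda$ with $b'$ in
  a fixed compact set. Then $g(b+s/\Lambda)$ is a constant multiple of
  $e^{L_\lambda(s)/\Lambda}g(b'+s/\Lambda)$. The parameters
  $b',1/\Lambda$ and $L_\lambda/\Lambda$ are bounded, and we conclude
  as before.
\end{proof}

\begin{Prop}\label{prop:composition}
  Let $g:\C^k\to\C$ be a special function of rank $\rho$, let
  $h:\C^n\to\C^k$ be $T$-tame, and let $\alpha>1$. Then $g\circ h$ is
  $T'$-tame, where
  \begin{equation}
    T'(r)=\max\big\{T(r),\ C(1+M(\alpha r,h))^\rho\big\}
  \end{equation}
  and $C$ depends only on $\alpha$.
\end{Prop}
\begin{proof}
  Let $M=1+M(\alpha r,h)$ and $C=1+2/(\alpha-1)$. By the Cauchy
  estimates $\|dh\|<CM/r$ on the ball of radius $(1+\alpha)r/2$. If
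  $|a|\le r$ and $\e\le r/T'(r)$ then this ball contains $B(a,\e)$.
  Therefore, with $\Lambda=M^{\rho-1}$, the map
  \begin{equation}
    s(w):=\Lambda\big(h(a+\e w)-h(a)\big)
  \end{equation}
  sends $B_1$ into the unit ball of $\C^k$. These maps form a tame set,
  since $h$ is $T$-tame. We have
  $g(h(a+\e w))=g(h(a)+s(w)/\Lambda)$ and
  $\Lambda\ge(1+|h(a)|)^{\rho-1}$. The claim now follows from
  Lemmas~\ref{lem:special} and~\ref{lem:closure}(4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
  Polynomial maps are $1$-tame. By Proposition~\ref{prop:composition}
  the set $G_i$ is $T_i$-tame with $T_i(r)=Cr^{\rho_i}$, for a suitable
  $C$. The same then holds for the set of all functions $f_i$ allowed
  in the statement, and we apply Theorem~\ref{thm:tame}.
\end{proof}

\subsection{The size of the exponents}

Proposition~\ref{prop:composition} gives a scale for an elementary
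function in terms of an expression representing it. To pass to the
growth of the function itself we must rule out cancellation. The
following is a quantitative version of Borel's classical argument
\cite{borel}.

\begin{Lem}\label{lem:borel}
  Let $p_1,\ldots,p_s$ be polynomials and $h_1,\ldots,h_s$ entire
  functions on $\C^n$. Suppose that the functions $u_j=p_je^{h_j}$ are
  linearly independent over $\C$, and that $f=u_1+\dots+u_s$ is not
  constant. Then for every $\alpha>1$,
  \begin{equation}
    M(r,h_j)=O\big(\log(2+M(\alpha r,f))\big),\qquad r\ge1.
  \end{equation}
\end{Lem}
\begin{proof}
  We may suppose that $\alpha\le2$. Put
  \begin{equation}
    L:=\log(2+M(\alpha r,f)),\qquad H(t):=2+\max_jM(t,h_j).
  \end{equation}
  Since $f$ is not constant, $1+\log r=O(L)$.

  By linear independence the vectors
  $(\partial^\nu u_1(0),\ldots,\partial^\nu u_s(0))$ span $\C^s$ as
  $\nu$ ranges over all multi-indices. Choose $\nu_1,\ldots,\nu_s$
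  giving a basis, and set
  \begin{equation}
    a_{ij}:=e^{-h_j}\partial^{\nu_i}u_j,\qquad\Delta:=\det(a_{ij}).
  \end{equation}
  Then $\Delta(0)\ne0$ and $\sum_ja_{ij}e^{h_j}=\partial^{\nu_i}f$.
  Cramer's rule gives
  \begin{equation}\label{eq:cramer}
    \Delta\,e^{h_j}=\Delta_j,
  \end{equation}
  where $\Delta$ and $\Delta_j$ are fixed polynomials in the
  coordinates and the partial derivatives of $h_1,\ldots,h_s,f$.

  Let $r\le t<t'\le\alpha r$, and write
  \begin{equation}
    t'':=\frac{t+t'}2,\qquad\kappa:=\frac r{t'-t}\ge1,\qquad
    E:=\log H(t')+\log\kappa+L.
  \end{equation}
  By the Cauchy estimates, $\log^+|\Delta|$ and $\log^+|\Delta_j|$ are
  $O(E)$ on $\bar B_{t''}$. The mean of $\log|\Delta|$ over the sphere
  of radius $t''$ is at least $\log|\Delta(0)|$, so the mean of
  $\log^+|1/\Delta|$ is $O(E)$. By~\eqref{eq:cramer} the mean of
  $\max(\Re h_j,0)$ over this sphere is $O(E)$ as well. The Poisson
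  formula in $\R^{2n}$ now bounds $\Re h_j$ from above by
  $O(\kappa^{2n-1}E)$ on the ball of radius $(t+t'')/2$. Applying the
  Borel--Carath\'eodory inequality on each complex line through the
  origin, we obtain
  \begin{equation}
    H(t)\le C\kappa^{2n}\big(\log H(t')+\log\kappa+L\big).
  \end{equation}

  It remains to absorb $\log H(t')$. Let $\theta=2^{-2n-2}$. The
  inequality $K\log H\le\theta H+K\log(K/\theta)$, with
  $K=C\kappa^{2n}$, gives
  \begin{equation}
    H(t)\le\theta H(t')+O(\kappa^{2n+1}L).
  \end{equation}
  We apply this to consecutive terms of the sequence
  $t_i=\alpha r-2^{-i}(\alpha-1)r$, for which $t_0=r$ and
  $\kappa=O(2^i)$. After $q$ steps we have
  \begin{equation}
    H(r)\le\theta^qH(\alpha r)+O(L)\sum_{i<q}2^{-i}.
  \end{equation}
  Letting $q\to\infty$ finishes the proof.
\end{proof}

\subsection{Elementary functions}

Let $\cR_0$ be the ring of polynomials on $\C^n$, and let $\cR_{k+1}$
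consist of the finite sums $\sum p_je^{h_j}$ with $p_j\in\cR_0$ and
$h_j\in\cR_k$. This is an increasing sequence of rings, and its union
is the ring of elementary entire functions.

\begin{Prop}\label{prop:elementary}
  Let $f$ be an elementary entire function and $\alpha>1$. Then $f$ is
  $T$-tame with $T(r)=C\log(2+M(\alpha r,f))$, for a suitable constant
  $C$.
\end{Prop}
\begin{proof}
  We prove the claim for $f\in\cR_k$ and all $\alpha$ by induction on
  $k$. Polynomials are $1$-tame, so let $f\in\cR_{k+1}$ be nonconstant.
  Write $f=\sum p_je^{h_j}$ with $h_j\in\cR_k$, using as few terms as
  possible. The terms are linearly independent over $\C$, since a
  relation would allow us to eliminate one of them.

  Put $\beta=\sqrt\alpha$. By induction $h_j$ is $T_j$-tame with
  $T_j(r)=O(\log(2+M(\beta r,h_j)))$. The exponential has rank $1$, so
  by Proposition~\ref{prop:composition} the function $e^{h_j}$ is
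  $T_j'$-tame with
  \begin{equation}
    T_j'(r)=O(1+M(\beta r,h_j))=O\big(\log(2+M(\alpha r,f))\big).
  \end{equation}
  The second estimate is Lemma~\ref{lem:borel}, applied at the radius
  $\beta r$ with $\beta$ in place of $\alpha$. The claim for $f$
  follows by taking products and sums.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elementary}]
  Apply Proposition~\ref{prop:elementary} to each $f_i$, and then
  Theorem~\ref{thm:tame}, both with $\sqrt\alpha$ in place of $\alpha$.
\end{proof}

\end{document}
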